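\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\PSL}{PSL}

\title{Fractal lower bounds for resonances of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every convex cocompact hyperbolic surface of genus at least 13 and every small $\alpha>0$, we show that the region $\Real s\ge-|\Imag s|^\alpha$ contains at least $T^{1+\alpha+\nu}$ resonances up to height $T$. Here $\nu>0$ is proportional to the dimension of the limit set of a subsurface. A single closed geodesic accounts for only $T^{1+\alpha}$, and Zworski's fractal upper bound has the same form with $\nu=(1-\alpha)\delta$. The curvature stays constant, so only finitely many parameters are varied. The optimal power and the case of strips remain open.
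\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $M=\Gamma\backslash\mathbb H^2$ be a convex cocompact hyperbolic surface of infinite area, and write $\delta_\Gamma$ for the dimension of the limit set of $\Gamma$. The Selberg zeta function
\[
Z_\Gamma(s)=\prod_{\gamma}\prod_{k\ge0}\big(1-e^{-(s+k)\ell_\gamma}\big),
\]
where $\gamma$ runs over primitive conjugacy classes and $\ell_\gamma$ is the translation length, continues to an entire function. Its nonreal zeros, with their orders $m_\Gamma(s)$, are the nonreal resonances of the Laplacian on $M$~\cite{pp}. Put
\[
N_\Gamma(\alpha,T)=\sum\{m_\Gamma(s)\mid 1\le|\Imag s|\le T,\ \Real s\ge-|\Imag s|^\alpha\}.
\]
Zworski~\cite{z} proved the fractal Weyl bound
\begin{equation}\label{e:upper}
N_\Gamma(\alpha,T)\le CT^{1+\alpha+(1-\alpha)\delta_\Gamma},\qquad 0\le\alpha\le1.
\end{equation}
For the hyperbolic cylinder, $\delta_\Gamma=0$, the resonances form a lattice, and $N_\Gamma\asymp T^{1+\alpha}$. We show that a fractal trapped set does raise the power.

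\begin{theo}\label{t:1}
Fix a topological type of genus at least $13$. For almost every $M$ in the corresponding Teichm\"uller space there is $\nu_M>0$ such that, for each $\alpha\in(0,10^{-4}]$ and all large $T$,
\[
N_\Gamma(\alpha,T)\ge T^{1+\alpha+\alpha\nu_M}.
\]
\end{theo}

This is a consequence of a local statement, which also identifies $\nu_M$. Let $M_0\subset M$ be a compact connected essential subsurface with nonabelian fundamental group $\Gamma_0\subset\Gamma$, and assume that
\begin{equation}\label{e:top}
M\setminus M_0\text{ is connected and has genus at least }12.
\end{equation}
In genus at least $13$ a one-holed torus will do. The dimension $\delta_0=\delta_{\Gamma_0}>0$ is a continuous function on Teichm\"uller space, which we equip with any smooth measure.

\begin{theo}[Main theorem]\label{t:2}
Assume \eqref{e:top}. Let $0<\alpha\le10^{-4}$ and let $\mathcal K$ be a compact subset of Teichm\"uller space. For large $T$, the bound
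\begin{equation}\label{e:main}
\sum_{|s-iT|<T^\alpha}m_\Gamma(s)\ge T^{2\alpha+\alpha\delta_0/900}
\end{equation}
holds for all $M\in\mathcal K$ outside a set of measure $\mathcal O((\log T)^{-2})$.
\end{theo}

In Theorem~\ref{t:1} one can then take $\nu_M=\delta_0/1000$. On the open set where $\delta_0>\delta_\Gamma/2$, the excess of the counting exponent over $1+\alpha$ therefore lies almost everywhere between $\alpha\delta_\Gamma/2000$ and $\delta_\Gamma$. We have not optimized the numerical constants.

Fractal upper bounds begin with Sj\"ostrand~\cite{sj}, who worked in large regions like those of \eqref{e:upper}. In discs of fixed size the bound $\mathcal O(T^{\delta_\Gamma})$ is due to Guillop\'e--Lin--Zworski~\cite{glz} for Schottky groups, and to Datchev--Dyatlov~\cite{dd} for all convex cocompact quotients. Improvements to the right of $\Real s=\delta_\Gamma/2$ were found by Naud~\cite{n}, Dyatlov~\cite{d}, Cunningham~\cite{cu} and Soares~\cite{so}. The fractal Weyl conjecture~\cite{lsz} predicts that the exponent is attained in wide strips.

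Lower bounds have stayed far behind. Guillop\'e--Zworski found $\gtrsim T^2$ resonances in the disc of radius $T$, without locating them~\cite{gz1}, and $\Omega(T^{1-\varepsilon})$ in strips~\cite{gz2}. Jakobson--Naud~\cite{jn} obtained local lower bounds along sequences. These are logarithmic in general, and polynomial for subgroups of arithmetic groups with $\delta_\Gamma>3/4$. Fractal asymptotics are known for the Walsh models of Nonnenmacher--Zworski~\cite{nz}. We know of no earlier lower bound in the regions of \eqref{e:upper} with a power above $1+\alpha$ for a nonarithmetic hyperbolic surface.

Our results do not prove the fractal Weyl conjecture. The power is smaller than the one in \eqref{e:upper}, and the gain disappears as $\alpha\to0$. It would be very interesting to keep a power gain in a strip.

\subsection*{Outline of the proof of Theorem~\ref{t:2}}
If $Z_\Gamma$ has few zeros near $iT$, then it is not very large there. We show that it is large at some complex point of Teichm\"uller space, and return to real points by plurisubharmonicity. This use of complex parameters goes back to Christiansen~\cite{ch}; see also~\cite{bchp}.

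The complex point is reached in a direction that shortens no closed geodesic, a variant of Thurston's strip deformations~\cite{th,dgk}. At frequency $T$, an imaginary step in this direction removes from the Euler product every geodesic that is strictly lengthened. What remains is the zeta function of a subgroup $\Gamma_0*\langle\beta_1\rangle*\langle\beta_2\rangle$, where $\beta_1,\beta_2$ are words of length $\asymp\log T$.

For $\Gamma_0*\langle\beta_1\rangle$ the zeta function is an explicit sum of products of confluent Vandermonde determinants. Its largest term has the size we want, but the sum may cancel. We show that a perturbation of small rank makes the largest term dominate. Any cancellation must then show up as a few enormous singular values of the scattering kernel.

Sj\"ostrand~\cite{sj2} removes such degeneracies with a random potential. We have only the three parameters of $\beta_2$. They suffice because the rank is so small that the singular values have a wide gap, and a Wronskian estimate then applies. Giving each edge of a graph many Taylor coefficients, so that the defect is small relative to the dimension, is similar in spirit to the subspace design method for matchings~\cite{gk,cggrt,ks}.

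\subsection*{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:proof} both theorems are derived from a geometric statement, Lemma~\ref{l:deform}, and the main lemma, Lemma~\ref{l:main}.
\item In \S\ref{s:prelim} we collect three facts from complex analysis.
\item In \S\ref{s:deform} we prove Lemma~\ref{l:deform}.
\item In \S\ref{s:transfer} we compute the transfer operator of the subgroup.
\item In \S\ref{s:rank} we construct the perturbation of small rank.
\item In \S\ref{s:mainlemma} we prove Lemma~\ref{l:main}.
\item Appendix~\ref{s:vander} contains the bound on confluent Vandermonde determinants.
\end{itemize}
Sections \ref{s:transfer}--\ref{s:mainlemma} can be read without \S\ref{s:deform}.

\section{Proof of Theorem~\ref{t:2}}\label{s:proof}

The statement is local. In \S\ref{s:arcs} we introduce parameters $\theta\in\mathbb R^d$, near a point $\theta_*$, which map submersively onto a neighborhood of any given point of Teichm\"uller space. The group elements depend holomorphically on $\theta$. We work in a small ball $\mathcal B$ about $\theta_*$, and put $\delta_*=\delta_0(\theta_*)$. Constants $c,C>0$ may depend on $\theta_*$ and $\alpha$, but not on $\theta$ or on the large parameter $T$. Set
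\begin{equation}\label{e:par}
\begin{gathered}
\tau=\log T,\quad \mu=\lfloor T^\alpha\tau^{-10}\rfloor,\quad G=\mu\tau,\quad L=\alpha\tau/400,\\
\sigma=G/L,\quad R=T^\alpha\tau^{-2},\quad\Lambda=T^{1.7\alpha}.
\end{gathered}
\end{equation}

\begin{lemm}\label{l:deform}
For $\theta_T\in\mathcal B$ there are words $\beta_1,\beta_2$ such that $\Gamma'=\Gamma_0*\langle\beta_1\rangle*\langle\beta_2\rangle$ is a free factor of $\Gamma$, and a map $\Theta(\theta,\zeta)\in\mathbb C^d$, $\zeta=(\zeta_0,\dots,\zeta_4)$, with $\Theta(\theta,0)=\theta$. This map is holomorphic and uniformly bounded on a fixed complex neighborhood of $\overline{\mathcal B}\times\{0\}$, and real on real points. For real $\theta$ with $|\theta-\theta_T|\le1/\tau$:
\begin{enumerate}
\item At the parameter $\theta$ we have
\[
\beta_1(z)=p_1-\frac{q_1}{z-p_2},\qquad\beta_2(z)=p_3-\frac{q_2}{z-p_4},
\]
with $q_1\asymp T^{7\alpha-1}$ and $c\le T^2q_2\le1/100$. The $\Gamma_0$-translates of the four intervals $[p_i-c,p_i+c]$ are pairwise disjoint and lie in $[-C,C]$.
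\item At $\Theta(\theta,\zeta)$ the data $\Gamma_0,p_1,p_2$ are unchanged, while $(q_1,q_2,p_3,p_4)$ becomes $(q_1e^{-\zeta_1},q_2e^{-\zeta_2},p_3+\zeta_3,p_4+\zeta_4)$.
\item At $\zeta=0$ we have $\partial_{\zeta_2}\ell_\gamma\ge-CT^{-2}\ell_\gamma$ for all $\gamma$, and $\partial_{\zeta_0}\ell_\gamma\ge cT^{-2/5}$ unless $\gamma$ is conjugate into $\Gamma'$.
\end{enumerate}
\end{lemm}

Fix such a $\theta$. Let $Z(s,\zeta)$ and $Z'(s,\zeta)$ be the Euler products of $\Gamma$ and $\Gamma'$ at $\Theta(\theta,\zeta)$, with the lengths continued holomorphically. By (2), $Z'$ does not depend on $\zeta_0$.

\begin{lemm}[Main lemma]\label{l:main}
There are $s$ and $\zeta_1,\dots,\zeta_4$ with
\[
|s-\sigma-iT|\le1/T,\quad|\zeta_1|,|\zeta_3|,|\zeta_4|\le C_0G/T,\quad|\zeta_2+3i\Lambda/T|\le\tfrac32\Lambda/T,
\]
such that $Z'(\cdot,\zeta)$ continues holomorphically to the rectangle
\[
\mathcal R=\{s'\mid\sigma-\mu-1\le\Real s'\le T^{1/2},\ |\Imag s'-T|\le3R\},
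\]
and
\begin{enumerate}
\item $\log|Z'(s',\zeta)|\le T^{3\alpha}$ for $s'\in\mathcal R$;
\item $\log|Z'(s,\zeta)|\ge c\mu G\,T^{0.95\,\alpha\delta_*/800}$.
\end{enumerate}
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:2} assuming Lemmas~\ref{l:deform} and~\ref{l:main}]
Shrink $\mathcal B$ so that $\delta_0\le1.05\,\delta_*$ on it. Suppose that \eqref{e:main} fails on a set $E\subset\mathcal B$ of measure at least $\tau^{-2}$. By Lemma~\ref{l:few}, for parameters in $E$,
\begin{equation}\label{e:Q}
\log|Z_\Gamma(s')|\le Q:=C\tau T^{2\alpha+1.05\,\alpha\delta_*/900},\qquad|s'-iT|\le11R.
\end{equation}
Choose $\theta_T$ so that $E$ fills a fraction at least $c\tau^{-2}$ of the ball of radius $1/(2\tau)$ about it. Let
\[
\begin{gathered}
\Omega=\{\zeta\mid|\zeta_0|<T^{-1/2},\ |\zeta_2|<5\Lambda/T,\ \Imag\zeta_0<0,\ \Imag\zeta_2<0,\\
|\zeta_1|,|\zeta_3|,|\zeta_4|<2C_0G/T\},
\end{gathered}
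\]
and let $\Omega_{\mathbb R}$ be the product of the middle halves of the five real diameters. For $\zeta\in\Omega_{\mathbb R}$ the map $\Theta(\cdot,\zeta)$ is $\mathcal O(T^{-1/2})$-close to the identity in $C^1$. By Fubini's theorem there is a $\theta$ with $|\theta-\theta_T|\le1/\tau$ such that $\Theta(\theta,\zeta)\in E$ for a fraction at least $c\tau^{-2}$ of $\zeta\in\Omega_{\mathbb R}$. We fix this $\theta$.

Complex parameters near $\theta_*$ define Schottky groups, so each $\ell_\gamma$ is holomorphic with positive real part on a fixed neighborhood. Harnack's and Cauchy's inequalities give
\[
\ell_\gamma(\Theta(\theta,\zeta))=\ell_\gamma(\theta)+\textstyle\sum_j\zeta_j\partial_{\zeta_j}\ell_\gamma+\mathcal O(|\zeta|^2\ell_\gamma(\theta)),\qquad\partial_{\zeta_j}\ell_\gamma=\mathcal O(\ell_\gamma(\theta)).
\]
Let $\zeta\in\overline\Omega$, $\Real s'\ge C_1G$ and $|\Imag s'-T|\le3R$. By Lemma~\ref{l:deform}(3), for large $C_1$,
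\[
\big|e^{-(s'+k)\ell_\gamma(\Theta(\theta,\zeta))}\big|\le e^{-(2+k/2)\ell_\gamma(\theta)}\exp\big(-\tfrac T2|\Imag\zeta_0|\,\partial_{\zeta_0}\ell_\gamma\big).
\]
In this range we therefore have
\begin{equation}\label{e:apriori}
|Z|\le C,\qquad\text{and}\qquad|Z-Z'|\le Ce^{-cT^{1/10}}\ \text{ if }\zeta_0=-\tfrac i2T^{-1/2}.
\end{equation}

Take $s,\zeta_1,\dots,\zeta_4$ from Lemma~\ref{l:main}, put $\zeta_0=-\frac i2T^{-1/2}$, and call the resulting point $\hat\zeta$. Consider the Taylor terms
\[
Z_k(\zeta)=\frac{(-R)^k}{k!}\,\partial_s^kZ(s+R,\zeta),
\]
and define $Z_k'$ in the same way. Cauchy's estimate on the circle of radius $R-C_1G$, together with \eqref{e:apriori}, gives
\begin{equation}\label{e:taylor}
|Z_k|\le Ce^{Ck\tau^{-7}}\text{ on }\overline\Omega,\qquad|Z_k(\hat\zeta)-Z'_k(\hat\zeta)|\le Ce^{k-cT^{1/10}}.
\end{equation}
If $\Theta(\theta,\zeta)\in E$ and $k\ge Q$, then $|Z_k(\zeta)|\le e^Q9^{-k}\le e^{-k}$ by \eqref{e:Q}. Rescale each factor of $\Omega$ to unit size and apply Lemma~\ref{l:psh}. This yields
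\[
\log|Z_k(\hat\zeta)|\le C+Ck\tau^{-7}-ck\tau^{-2}\le C,\qquad k\ge Q.
\]
Finally, Lemma~\ref{l:main}(1) on the circle of radius $R+\mu$ shows that $Z'(s,\hat\zeta)=\sum_kZ'_k(\hat\zeta)$, and that the terms with $k>T^{4\alpha}$ contribute $o(1)$. For the other terms we use \eqref{e:taylor}. The result is $\log|Z'(s,\hat\zeta)|\le Q$. This contradicts Lemma~\ref{l:main}(2), because $1.05/900<0.95/800$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Fix a rational $\alpha'\le10^{-4}$. Apply Theorem~\ref{t:2}, Fubini's theorem and the Borel--Cantelli lemma. For almost every $M$ and all large $j$, the bound \eqref{e:main} with $\alpha'$ in place of $\alpha$ then holds for at least half of the heights in $[2^j,2^{j+1}]$. A given zero is counted for a set of heights of measure $\mathcal O(2^{j\alpha'})$. Hence $N_\Gamma(\alpha,T)\ge cT^{1+\alpha'+\alpha'\delta_0/900}$ for every $\alpha>\alpha'$ and all large $T$. Now take $\alpha'$ close to $\alpha$.
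\end{proof}

\section{Complex analytic preliminaries}\label{s:prelim}

We use the bound $\log|Z_\Gamma(s)|\le C(1+|s|)^2$ of~\cite{glz}; see also~\cite[Chapter 15]{bo}. Its proof depends only on the configuration of Schottky discs, so it is uniform on $\mathcal B$.

\begin{lemm}\label{l:few}
If $Z_\Gamma$ has at most $n$ zeros in $\{|s-iT|<T^\alpha\}$, where $n\ge1$, then $\log|Z_\Gamma(s)|\le Cn\tau$ for $|s-iT|\le T^\alpha/\tau$.
\end{lemm}
\begin{proof}
Let $s_*=2+iT$ and $\varrho=T^\alpha/2$. Let $s_j$ be the zeros with $|s_j-s_*|<\varrho$; they satisfy $\Real s_j<1$. Put $f(s)=Z_\Gamma(s)\prod_j(s_*-s_j)/(s-s_j)$. On $|s-s_*|=2\varrho$ we have $|f|\le|Z_\Gamma|$. The maximum principle and the Borel--Carath\'eodory inequality give $|\log f|\le CT^2$ on $|s-s_*|\le\varrho/2$.

On the right half of this disc, $|\log f|\le Cn\tau$. In the left half, the arc has harmonic measure $\mathcal O(1/\tau)$ at the points in question. The two constants theorem for $\log f$ gives $|\log f|\le Cn\tau\cdot T^{C/\tau}\le Cn\tau$ there, and the lemma follows.
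\end{proof}

\begin{lemm}\label{l:psh}
Let $\Omega$ be a product of unit discs and half-discs with real diameters $[-1,1]$, and let $K\subset\Omega$ be compact. There is $c>0$ with the following property. If $u$ is plurisubharmonic near $\overline\Omega$ and $u\le0$ on $\overline\Omega$, then
\[
\sup_Ku\le c\int_{[-1/2,1/2]^n}u.
\]
\end{lemm}
\begin{proof}
For a half-disc, the density of harmonic measure is bounded below on $[-1/2,1/2]$. For a disc, first apply the sub-mean value inequality on a small circle, a fixed fraction of which stays away from the real axis. Then treat the variables one at a time.
\end{proof}

The last fact follows from repeated use of Hadamard's three circle theorem.

\begin{lemm}\label{l:three}
Let $K$ be a compact subset of a polydisc on which $F$ is holomorphic. Suppose that $|F|\le e^B$ and $\sup_K|F|\ge e^{-B}$. Then $\sup|F|\ge e^{-CB\tau}$ on every polydisc of radius $T^{-2}$ centered in $K$.
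\end{lemm}

\section{Deformations of hyperbolic surfaces}\label{s:deform}

\subsection{Cutting along arcs}\label{s:arcs}
Take $M_0$ and ten annuli. Join them by twelve bands into two \emph{chains} of five annuli, both beginning and ending on one boundary circle of $M_0$. Each annulus has one band on each of its two boundary circles.

The chains and a collar of that circle form a surface of Euler characteristic $-12$. If its genus is $g$, it has $13-2g$ outer boundary circles. Merging them by further bands gives genus $12-g\le12$. With more bands we can connect the other boundary circles of $M_0$ and reach any larger genus and any number of ends. By \eqref{e:top} and the classification of surfaces, the pair $(M,M_0)$ arises in this way.

Thus disjoint arcs cut $M$ into a piece with group $\Gamma_0$ and ten annuli. Twelve of them are \emph{chain arcs}, and we call the others \emph{extra arcs}. No piece is a disc, so we can realize the arcs as disjoint complete geodesics orthogonal to the boundary of the convex core.

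Choose a lift of each piece and an upper half-plane coordinate for it. For the first piece, let $\infty$ be an interior point of its ideal boundary. For an annulus, let the stabilizer be generated by $z\mapsto\rho z$, $\rho>1$; we also write $\rho$ for this map. The lifts of an adjacent arc $e$ cut off intervals $\rho^jY_e$, $j\in\mathbb Z$, and all these intervals are disjoint. We label the two chain arcs $1,2$ in the order of the chain, with $Y_1\subset(-\infty,0)$ and $Y_2\subset(0,\infty)$.

To each arc belongs a transition map in $\PSL_2(\mathbb R)$ between the coordinates on its two sides. The parameter $\theta$ consists of these maps, the numbers $\rho$, and free generators of $\Gamma_0$. The generators of $\Gamma$ are words in these data and can be varied independently, so the map to Teichm\"uller space is a submersion. After enlarging the intervals slightly, we can keep them fixed for $\theta\in\mathcal B$.

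For a vector field $H=(h_0+h_1z+h_2z^2)\partial_z$ and a geodesic from $\xi$ to $x$, put
\[
\langle H\rangle=\frac{2h_0+h_1(x+\xi)+2h_2x\xi}{x-\xi}.
\]
This quantity is M\"obius invariant. If the geodesic is the axis of $\gamma$, it is the derivative of the length of $e^{\zeta H}\gamma$ at $\zeta=0$, as one sees by taking $\xi=0$, $x=\infty$. When several factors of a word vary, their contributions add.

A \emph{strip deformation} at an arc multiplies its transition map by $e^{\zeta H}$, where $H$ translates perpendicularly to the arc and moves the two sides apart. In a suitable coordinate $H=z\partial_z$ and $|\xi|<1<|x|$. Each crossing of the arc by a closed geodesic thus contributes $(x+\xi)/(x-\xi)\ge c$.

\subsection{Selecting a winding number}\label{s:wind}
Fix an annulus and a large integer $m$. Let $g_e$ be the transition map into the annulus across $e$. A \emph{passage} of a closed geodesic through the annulus is a subword $g_e^{-1}\rho^kg_{e'}$. The corresponding lift runs from $\xi\in Y_e$ to $x\in\rho^kY_{e'}$.

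The function $g=2(u+1/v)$ on $(-Y_1)\times Y_2$ satisfies $\max g<\rho\min g$. So we can fix $b$ with
\[
(1-\rho^{-1})\max g<b<(\rho-1)\min g.
\]
Put $\epsilon=b\rho^{-m}$ and $H_1=-(1+\rho^{-m}z^2)\partial_z$. We deform by
\begin{equation}\label{e:wind}
\rho\mapsto\rho_\zeta=\rho e^{\epsilon\zeta},\qquad g_1\mapsto e^{\zeta H_1}g_1,\qquad g_2\mapsto\rho_\zeta^{-m}e^{\zeta H_1}\rho^mg_2.
\end{equation}
This leaves $g_1^{-1}\rho^mg_2$ exactly unchanged. The deformation is holomorphic and bounded uniformly in $m$, since $\rho^{-m}_*H_1=-(\rho^{-m}+z^2)\partial_z$. The field acting on $g_2$ is $H_2=-(\rho^{-m}+m\epsilon z+z^2)\partial_z$, and we put $H_e=0$ for extra arcs. A passage contributes $\langle H\rangle$ to the derivative of the length, where
\[
H=\rho^k_*H_{e'}-H_e+k\epsilon z\partial_z.
\]
The reversed passage contributes the same amount.

\begin{lemm}\label{l:wind}
A passage between chain arcs, other than $(g_1^{-1}\rho^mg_2)^{\pm1}$, contributes at least $c\rho^{-m}$. Every passage contributes at least $-C$.
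\end{lemm}
\begin{proof}
Let $(e,e')=(1,2)$ and $k=m+j$. Write $\xi=-u$ and $x=\rho^kv$. Then $H=\big(1-\rho^j+j\epsilon z+(\rho^{-m}-\rho^{-k})z^2\big)\partial_z$, and
\[
(x+u)\langle H\rangle=\rho^jv\big[(\rho^{-j}-1)g+jb\big]-j\epsilon u.
\]
For $j\ge1$ the bracket is at least $cj$, and $x+u\le C\rho^{m+j}$. For $j\le-1$ the bracket is at least $c(\rho^{|j|}-1)$, the last term is positive, and $x+u\le C\rho^m$. In both cases $\langle H\rangle\ge c\rho^{-m}$.

If $e=e'$, we may assume $k\ge1$, and then $|x-\xi|\asymp\rho^k$. For $e=1$ we have $x<\xi<0$ and
\[
|x-\xi|\langle H\rangle=2(\rho^k-1)+k\epsilon|x+\xi|+\mathcal O(\rho^{k-m}).
\]
For $e=2$ we have $x>\xi>0$ and
\[
|x-\xi|\langle H\rangle=2(1-\rho^{-k})x\xi+k\epsilon(x+\xi)+\mathcal O(\rho^{k-m}).
\]
In both cases $\langle H\rangle\ge c$.

For a general passage the first two terms of $H$ contribute $\mathcal O(1)$, because each arc is crossed inside the convex core. The third contributes a positive amount once $|k|$ is large.
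\end{proof}

\subsection{Proof of Lemma~\ref{l:deform}}
Choose $m$ for each annulus so that, at $\theta_T$, we have $\rho^m\asymp T^{(1-7\alpha)/5}$ in the first chain and $\rho^m\asymp T^{2/5}$ in the second, the latter with a large constant. These relations persist for $|\theta-\theta_T|\le1/\tau$. Let $\beta_1,\beta_2$ be the words that run through the two chains with these winding numbers. Each uses every band of its chain once, so $\Gamma'$ is a free factor.

The points $p_i=\beta^{\pm1}(\infty)$ lie behind the four chain arcs adjacent to the first piece. This gives the separation in (1). Since the $p_i$ are bounded, $q\asymp\|\beta\|^{-2}\asymp e^{-d(o,\beta o)}$ for a fixed $o\in\mathbb H^2$. The segment from $o$ to $\beta o$ crosses six arcs near the convex core, so its length is $\sum m\log\rho+\mathcal O(1)$. This proves (1).

The parameter $\zeta_0$ acts by \eqref{e:wind} in all ten annuli, and by a large constant multiple of a strip deformation at each extra arc. It fixes $\Gamma_0,\beta_1,\beta_2$. A crossing of an extra arc outweighs the two adjacent passages, and the core of an annulus lengthens at rate $\epsilon$. By Lemma~\ref{l:wind}, every closed geodesic lengthens at rate at least $cT^{-2/5}$ unless it is a word in $\Gamma_0,\beta_1,\beta_2$.

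The remaining parameters act on the transition maps at the ends of the chains, and so multiply $\beta_1,\beta_2$ on the left or right. For $\zeta_1$ we use dilation about $p_1$, and for $\zeta_3,\zeta_4$ translations. For $\zeta_2$, applied before the translations, we use the strip deformation at the first arc of the second chain whose axis ends at $p_3$. It shortens no geodesic. In the coordinate $-1/(z-p_3)$ it is a dilation by $e^{\zeta_2}$ about a bounded point. So it replaces $q_2$ by $q_2e^{-\zeta_2}$ and moves $p_4$ by $\mathcal O(q_2|\zeta_2|)$. We undo this motion by a translation, which accounts for the error $CT^{-2}\ell_\gamma$ in (3).

The $p_i$ and $q_i$ are uniformly bounded holomorphic functions on a fixed complex neighborhood, so $\Theta$ has the stated regularity.\qed

\section{Transfer operators}\label{s:transfer}

From now on $\Gamma_0,p_i,q_i$ are as in Lemma~\ref{l:deform}(1). We fix
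\[
\zeta_1=i\,\frac{G+\sigma\log(1/q_1)}{T},\qquad q=q_1e^{-\zeta_1},
\]
so that $|q^s|\asymp e^G$ when $|s-\sigma-iT|\le1/T$.

\subsection{Letters}
Write $1^*=2$, $2^*=1$, $3^*=4$, $4^*=3$. A \emph{letter} is a triple $a=(\gamma,a_-,a_+)$ with $\gamma\in\Gamma_0$ and $a_\pm\in\{1,2,3,4\}$, where $\gamma\ne1$ if $a_-=a_+$. Put
\[
h_a(z)=\frac{-1}{\gamma(p_{a_-}+z)-p_{a_+}}=x_a+\frac{\lambda_az}{1-\xi_az}.
\]
Here $x_a=-1/(\gamma p_{a_-}-p_{a_+})$ and $\xi_a=1/(\gamma^{-1}p_{a_+}-p_{a_-})$ are real and bounded, and $\lambda_a\asymp e^{-d(o,\gamma o)}$. The disjointness in Lemma~\ref{l:deform}(1) and bounded distortion give, for $a\ne b$,
\begin{equation}\label{e:sep}
|x_a-x_b|\ge c\lambda_a\ \text{ if }a_+=b_+,\qquad|\xi_a-\xi_b|\ge c\lambda_a\ \text{ if }a_-=b_-.
\end{equation}
They also give $\sum\lambda_a\le C$. By~\cite{su}, the number of $\gamma\in\Gamma_0$ with $d(o,\gamma o)\le x$ is $\asymp e^{\delta_0x}$. Distances vary by a factor close to $1$ over a small $\mathcal B$, up to a bounded error. Hence
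\begin{equation}\label{e:count}
\#\{a\mid a_-=1,\ a_+=2,\ \lambda_a\ge e^{-L/2}\}\ge cT^{0.95\,\alpha\delta_*/800}.
\end{equation}
We write $a\to b$ if $a_-=b_+^*$.

Let $q_a=q$ if $a_-\in\{1,2\}$, and $q_a=q_2e^{-\zeta_2}$ otherwise. On four copies of the Hardy space of a large fixed disc define
\[
(\mathcal Lf)_i(z)=\sum_{a_-=i}\big(q_ah_a'(q_az)\big)^sf_{a_+^*}\big(h_a(q_az)\big).
\]
The map $z\mapsto h_a(q_az)$ is $\gamma$ followed by the generator $\beta^{\pm1}$ with pole $p_{a_+}$, written in rescaled coordinates. Cyclic sequences of letters joined by arrows correspond to the conjugacy classes of $\Gamma'$ that do not meet $\Gamma_0$. A sequence with translation length $\ell$ contributes $e^{-s\ell}/(1-e^{-\ell})$ to the trace of a power of $\mathcal L$. As in~\cite{glz}, it follows that
\begin{equation}\label{e:det}
Z'(s,\zeta)=Z_{\Gamma_0}(s)\det(1-\mathcal L).
\end{equation}
All series converge absolutely near the right edge of $\mathcal R$, and \eqref{e:det} continues $Z'$ to $\mathcal R$. There $Z_{\Gamma_0}=1+o(1)$.

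\subsection{The matrix of Taylor coefficients}
Let $D_j=\partial^j/j!$. The term of $\mathcal L$ indexed by $a$ equals
\[
\sum_j\varphi_{a,j}(z)\,D_jf_{a_+^*}(x_a),\qquad\varphi_{a,j}(z)=(q_a\lambda_a)^{s+j}z^j(1-q_a\xi_az)^{-2s-j}.
\]
For $a\to b$ put $w=1-q_a\xi_ax_b$, $x_{ab}=x_b/w$ and $\xi_{ab}=\xi_a/w$. With $z=x_b+v$,
\[
\frac z{1-q_a\xi_az}=x_{ab}+\frac{v}{w^2(1-q_a\xi_{ab}v)}.
\]
Two binomial expansions now give $D_l\varphi_{a,j}(x_b)=B_l\,g_{ab}(l,j)\,(q_a\lambda_a)^{s+j}$, where
\begin{equation}\label{e:g}
\begin{gathered}
g_{ab}(l,j)=\sum_k\binom lk\xi_{ab}^{l-k}\,V_{ab}(k)\binom jkx_{ab}^{j-k},\\
V_{ab}(k)=\frac{w^{-2s-2k}}{B_k},\qquad B_k=\frac{q_a^k(2s)_k}{k!},
\end{gathered}
\end{equation}
and $(2s)_k$ is the rising factorial. For $s\in\mathcal R$ we have $|w^{2s}|=1+o(1)$, $|B_{k+1}/B_k|\le3T|q_a|$ and $|B_k|\ge|q_a|^k$.

After conjugation by a diagonal matrix, the entries $D_l\varphi_{a,j}(x_b)$ are therefore bounded by
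\begin{equation}\label{e:omega}
2\omega_{b,l}\,\omega_{a,j},\qquad\text{where }\omega_{a,j}^2=|(q_a\lambda_a)^s|\,T^{-j/2}.
\end{equation}
Since $\omega$ is summable, this matrix is of trace class. Its powers have the same traces as those of $\mathcal L$, so it has the same Fredholm determinant.

\section{Perturbation by finite rank operators}\label{s:rank}

In this section $|s-\sigma-iT|\le1/T$, and we use only the letters with $a_\pm\in\{1,2\}$. They describe the group $\Gamma_1=\Gamma_0*\langle\beta_1\rangle$. Let $W$ be the diagonal matrix with entries $W_a(j)=(q\lambda_a)^{s+j}B_j$, and put
\[
\mathsf M=W^{1/2}gW^{1/2}.
\]
Then $Z_{\Gamma_1}=Z_{\Gamma_0}\det(1-\mathsf M)$. The entries of $\mathsf M$ obey \eqref{e:omega} with $\omega_{a,j}^2\asymp e^G\lambda_a^\sigma T^{-j/2}$. Set
\[
\mathcal A=\{a\mid\lambda_a\ge e^{-20L}\},\qquad J=40\mu,\qquad\mathcal J=\mathcal A\times\{0,\dots,J-1\}.
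\]
Then $\#\mathcal A\le CT^{\alpha/20}$. Since $\sigma=o(G)$,
\begin{equation}\label{e:tail}
\sum\omega_{a,j}\le e^{G/2+o(G)},\qquad\sum_{(a,j)\notin\mathcal J}\omega_{a,j}\le e^{-19G/2+o(G)}.
\end{equation}
We also record that, for all $j$ and for $k\le T^{2\alpha}$,
\begin{equation}\label{e:ratio}
\Big|\frac{W_a(j+1)}{W_a(j)}\Big|\le CT^{14\alpha-1},\qquad\Big|\frac{V_{ab}(k+1)}{V_{ab}(k)}\Big|\asymp(k+1)T^{-7\alpha}.
\end{equation}

\begin{lemm}\label{l:rank}
There is a matrix $K$ on $\mathcal J$, of rank at most $r_0=\lfloor CT^{\alpha/10}\rfloor$ and norm at most $e^{o(G)}$, such that $\mathsf N=1-\mathsf M-W^{1/2}KW^{1/2}$ satisfies
\[
\|\mathsf N^{-1}\|\le e^{4G},\qquad\log|\det\mathsf N|\ge Q_*:=c\mu G\,T^{0.95\,\alpha\delta_*/800}.
\]
\end{lemm}

By \eqref{e:tail}, truncating $\mathsf M$ to $\mathcal J$ changes it by at most $e^{-8G}$ in trace norm. It is thus enough to treat the truncated matrix, with the bound $e^{3.6G}$ for the inverse. All indices are truncated for the rest of this section.

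\subsection{Expansion of the determinant}
By \eqref{e:g}, $g=\Xi VX$. The matrix $X$ maps the index $(a,j)$ to $(a\to b,k)$, has entries $\binom jkx_{ab}^{j-k}$, and is block diagonal in $a$. Likewise $\Xi$ is block diagonal in $b$. The Cauchy--Binet formula gives
\begin{equation}\label{e:CB}
\det(1-\Xi VXW)=\sum\pm\det\Xi_*\,\det X_*\prod_a\prod_{j\in I_a}W_a(j)\prod_{a\to b}\prod_{k\in I_{ab}}V_{ab}(k).
\end{equation}
The sum is over families of sets $I_a,I_{ab}\subset[0,J)$, and $\Xi_*,X_*$ are the corresponding submatrices. A term vanishes unless the array $d_{ab}=\#I_{ab}$ satisfies $\sum_bd_{ab}=\#I_a=\sum_bd_{ba}$ for all $a$. We call an array \emph{balanced} if its row sums equal its column sums.

For any array $d$ with row and column sums at most $J$, put $d_a=\sum_bd_{ab}$ and
\begin{align*}
\mathsf w(d)={}&\prod_a\prod_{j<d_a}|W_a(j)|\ \prod_{a\to b}\prod_{k<d_{ab}}|V_{ab}(k)|\\
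&\times\prod_a\prod_{b<b'}|x_{ab}-x_{ab'}|^{d_{ab}d_{ab'}}\ \prod_b\prod_{a<a'}|\xi_{ab}-\xi_{a'b}|^{d_{ab}d_{a'b}}.
\end{align*}
For balanced $d$ this is the modulus of the term in which all the sets are initial segments.

For a finite set $I\subset\mathbb N_0$ let $\exc I=\sum_{j\in I}j-\binom{\#I}2$. By \eqref{e:sep}, the nodes in each block are $cT^{-\alpha/20}$-separated. Apply Lemma~\ref{l:vander} and \eqref{e:ratio}. A unit of excess in $I_a$ costs a factor $CJ^2T^{14\alpha-1}$, and a unit in $I_{ab}$ costs $CJ^5T^{\alpha/10-7\alpha}$. So every term of \eqref{e:CB} is at most
\begin{equation}\label{e:term}
\mathsf w(d)\,\varepsilon^{\sum\exc I_a+\sum\exc I_{ab}},\qquad\varepsilon=T^{-1.9\alpha}.
\end{equation}

Let $d^*$ maximize $\mathsf w$ among balanced arrays. Compare it with the array that has $d_{aa}=\lfloor\mu/4\rfloor$ for the letters in \eqref{e:count} and no other entries. For those letters, $|W_a(j)V_{aa}(j)|\ge ce^{G/2}T^{-j}\ge e^{G/5}$ when $j<\mu/4$. After decreasing the constant in $Q_*$, we get
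\begin{equation}\label{e:wstar}
\log\mathsf w(d^*)\ge2Q_*.
\end{equation}

\subsection{Making one term dominate}
Multiply each $W_a(d_a^*-1)$ and $V_{ab}(d^*_{ab}-1)$ by $T$, and replace each $W_a(d^*_a)$ and $V_{ab}(d_{ab}^*)$ by $0$. Indices outside $[0,J)$ are ignored. Call the results $\widetilde W,\widetilde V$, and put
\[
\tilde g=\Xi\widetilde VX\widetilde WW^{-1},\qquad K=\tilde g-g.
\]
The rank of $K$ is at most $2(\#\mathcal A+(\#\mathcal A)^2)\le r_0$. Both $K$ and $\tilde g$ have norm at most $T^CC^J=e^{o(G)}$.

In the expansion of $\det(1-\tilde gW)$, the term of $d^*$ has modulus $\mathsf w_*=T^n\mathsf w(d^*)$, where $n$ is the number of its nonempty sets. Compare any other term with it, one set at a time. A wrong initial segment loses a factor $T$ or vanishes. There are at most $2^E$ sets of given cardinality and excess $E$. By \eqref{e:term}, the sum of the moduli of all terms is at most
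\begin{equation}\label{e:sum}
\mathsf w_*\Big(1+\frac JT+J\sum_{E\ge1}(2\varepsilon)^E\Big)^{r_0}=(1+o(1))\,\mathsf w_*.
\end{equation}
Hence $|\det(1-\tilde gW)|\ge\mathsf w_*/2$. With \eqref{e:wstar}, this is the required bound on the determinant.

\subsection{The inverse}
A cofactor of $1-\tilde gW$ is a signed sum of minors of $\tilde gW$ whose row and column sets differ in at most one prescribed element. We expand these minors as before. There are two changes. First, the excess of the row set may exceed that of the column set by $2J$, which costs $(CJ)^{2J}\le e^{G/100}$. Second, the array $d$ may be unbalanced, with a surplus of one in one row sum and in one column sum. We claim that for such $d$,
\begin{equation}\label{e:unbal}
\mathsf w(d)\le e^{2.4G}\,\mathsf w(d^*).
\end{equation}

Let $u_a$ be the smaller of the row and column sums at $a$. Assign the type $a_-$ to row $a$ and the type $b_+^*$ to column $b$, so that $a\to b$ exactly when the types agree. The totals of $u$ over rows and over columns of type $1$ differ by at most one. If they differ, we make them equal by lowering $u_a$ by one, at a letter whose two types differ.

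Now remove at most four units from $d$, so that its row and column sums are at most $u$. Then add at most four units, so that both equal $u$. The resulting array is balanced. We have lost at most two factors $|W_a(j)|\le e^{G+o(G)}$. By \eqref{e:sep} and \eqref{e:ratio}, each unit change alters the other factors of $\mathsf w$ by at most $T^{9\alpha J}\le e^{0.036G}$. This proves \eqref{e:unbal}.

Summing as in \eqref{e:sum}, we find $\|(1-\tilde gW)^{-1}\|\le e^{2.5G}$. Finally,
\[
(1-W^{1/2}\tilde gW^{1/2})^{-1}=1+W^{1/2}(1-\tilde gW)^{-1}\tilde gW^{1/2}
\]
has norm at most $e^{3.6G}$. This completes the proof of Lemma~\ref{l:rank}.

\section{Proof of the main lemma}\label{s:mainlemma}

The function $\det(1-\mathsf M)$ is holomorphic on $\mathcal R$ and nonzero near its right edge. Fix $s$ with $|s-\sigma-iT|\le1/T$ at which it does not vanish.

\subsection{The scattering kernel}
For $i,i'\in\{3,4\}$ put $v=p_i+y/T$ and $u=p_{i'}+y'/T$. Near the right edge of $\mathcal R$ define
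\[
S_{ii'}(y,y')=\sum_{\gamma\in\Gamma_1}\Big(\frac{\gamma'(v)}{(\gamma v-u)^2}\Big)^s,
\]
omitting $\gamma=1$ if $i=i'$. Replacing $\gamma$ by $\gamma^{-1}$ shows that $S_{ii'}(y,y')=S_{i'i}(y',y)$. Through its Taylor coefficients we regard $S$ as a complex symmetric matrix on $\mathcal H=H^2(\mathbb D)\oplus H^2(\mathbb D)$, where $\mathbb D$ is the unit disc.

Let $P_y(\xi)=(1-\xi y/T)^{-2s}$. Write $\gamma$ as a sequence of letters and expand as in \S\ref{s:transfer}, using
\[
B_l(y/T)^l(1-\xi y/T)^{-2s-l}=q^lD_lP_y(\xi).
\]
This gives
\begin{equation}\label{e:S}
S_{ii'}(y,y')=S^0_{ii'}(y,y')+q^s(\mathsf O_iP_y)^{\mathsf T}(1-\mathsf M)^{-1}\mathsf C_{i'}P_{-y'}.
\end{equation}
Here $S^0$ collects the words containing $\beta_1^{\pm1}$ at most once, and
\begin{align*}
(\mathsf O_iP)_{a,j}&=W_a(j)^{1/2}\sum_{\substack{a\to b\\ b_-=i}}\lambda_b^s\sum_kV_{ab}(k)\binom jkx_{ab}^{j-k}(q\lambda_b)^kD_kP(\xi_b+q\lambda_b\xi_{ab}),\\
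(\mathsf C_iP)_{a,j}&=W_a(j)^{1/2}\sum_{\substack{b\to a\\ b_+=i}}\lambda_b^s\sum_kV_{ba}(k)\binom jk\xi_{ba}^{j-k}(q\lambda_b)^kD_kP(x_b+q\lambda_bx_{ba}).
\end{align*}
Formula \eqref{e:S} continues $S$ meromorphically to $\mathcal R$, and the symmetry persists.

Since $|B_k|\ge|q|^k$, the term indexed by $b$ in $(\mathsf O_iP)_{a,j}$ is at most
\begin{equation}\label{e:Obound}
C\omega_{a,j}\lambda_b^\sigma\sup|P|,
\end{equation}
where the supremum is over a small fixed disc about $\xi_b$. The same holds for $\mathsf C_i$ with $x_b$.

Define $\mathsf O,\mathsf C:\mathcal H\to\ell^2$ by sending $y^k$ in the $i$th summand to the coefficient of $y^k$ in $\mathsf O_iP_y$ and in $q^s\mathsf C_iP_{-y}$ respectively. Then $S=S^0+\mathsf O^{\mathsf T}(1-\mathsf M)^{-1}\mathsf C$. The function $P_y$ is bounded for $|y|\le2$ and bounded $\xi$, so $S^0,\mathsf O,\mathsf C$ have norms at most $e^{2G}$.

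Now repeat the derivation of \eqref{e:det} with $\Gamma_1$ in place of $\Gamma_0$, and only the points $p_3,p_4$. If $h(z)=-1/(\gamma(p_i+z)-p_{i'})$, then the summand of $S_{ii'}$ is $h'(y/T)^s(1+y'h(y/T)/T)^{-2s}$. Expanding it in $y'$ gives
\begin{equation}\label{e:factor}
Z'(s,\zeta)=Z_{\Gamma_0}(s)\det(1-\mathsf M)\det(1-\kappa S\Psi),\qquad\kappa=(q_2e^{-\zeta_2})^s.
\end{equation}
Here $\Psi$ is the matrix of the symmetric bilinear form
\[
\Psi(f,\tilde f)=\sum_{k\ge0}\frac{(-t)^kk!}{(2s)_k}\Big(D_kf_3(y_3)D_k\tilde f_4(y_4)+D_k\tilde f_3(y_3)D_kf_4(y_4)\Big),
\]
with $t=T^2q_2e^{-\zeta_2}$ and $y_i=T\zeta_i$. Moving $p_3,p_4$ only moves the points at which the Taylor coefficients are taken, so $S$ does not depend on $\zeta_2,\zeta_3,\zeta_4$. The trace norm of $\Psi$ is bounded on the polydisc $|y_3|,|y_4|\le1/4$, $|t|\le1/8$.

\subsection{Singular values of the kernel}
Put $A=T^{1.1\alpha}$. Let $\Pi_i$ be the projection of $\mathcal H$ onto the polynomials of degree at most $A$ in the $i$th summand.

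\begin{lemm}\label{l:obs}
Let $i\in\{3,4\}$, and let $e$ be the basis vector of an index $(a_0,j_0)\in\mathcal J$. There is $\phi=\Pi_i\phi$ with $\|\phi\|\le e^A$ and $\|\mathsf O\phi-W^{1/2}e\|\le e^{-9G}$. The same holds for $\mathsf C$.
\end{lemm}
\begin{proof}
Let $b$ be the letter with $\gamma=1$, $b_-=i$ and $a_0\to b$. Put
\[
\eta_0=\xi_{a_0b},\qquad N=\lceil e^{40L}G\tau\rceil\le A\tau^{-7},\qquad F_1(\eta)=(1-c(\eta-\eta_0)^2)^N.
\]
The points $\xi_{ab}$ have imaginary parts $o(1/N)$. On the discs of radius $1/N$ about them, $|F_1|\le C$ if $c$ is small. Moreover $|F_1|\asymp1$ on the disc for $a=a_0$, and by \eqref{e:sep}, $|F_1|\le e^{-cG\tau}$ on the discs for $a\in\mathcal A\setminus\{a_0\}$.

Choose $F_0$ of degree less than $J$ so that $F=F_0F_1$ satisfies
\[
V_{a_0b}(k)D_kF(\eta_0)=\binom k{j_0}(-x_{a_0b})^{k-j_0},\qquad k<J.
\]
By \eqref{e:ratio} and Cauchy's estimates for $1/F_1$, we have $|F_0|\le T^{10\alpha J}\le e^{G/20}$ on bounded sets. Consider the vector with entries
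\begin{equation}\label{e:vec}
W_a(j)^{1/2}\sum_kV_{ab}(k)\binom jkx_{ab}^{j-k}D_kF(\xi_{ab})
\end{equation}
for $a\to b$, and $0$ otherwise. For $a=a_0$ and $j<J$ it agrees with $W^{1/2}e$, by binomial inversion. Its other entries in $\mathcal J$ are $\mathcal O(e^{-cG\tau})$. Since $|V_{ab}(k)|\le2$ for $k\le\deg F$, every entry is at most $Ce^{G/20}|W_a(j)|^{1/2}(CN)^j\le Ce^{G/20}\omega_{a,j}$. By \eqref{e:tail}, the vector is within $e^{-9.4G}$ of $W^{1/2}e$.

By \eqref{e:sep}, $\xi_b$ is at distance at least $c$ from the other real points $\xi_{b'}$ with $b'_-=i$. The Bernstein--Walsh theorem gives a polynomial $\chi$ of degree $\lceil\tau^2N\rceil$ that is within $e^{-c\tau^2N}$ of $1$ on a fixed neighborhood of $\xi_b$, and within the same distance of $0$ on a fixed neighborhood of the other points. Put
\[
P(\xi)=\lambda_b^{-s}\chi(\xi)\,F\Big(\frac{\xi-\xi_b}{q\lambda_b}\Big).
\]
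The last factor is at most $e^{C\tau N}$ on bounded sets. By \eqref{e:Obound}, $\mathsf O_iP$ differs from \eqref{e:vec} by $\mathcal O(e^{-c\tau^2N})$.

The coefficient of $y^k$ in $P_y$ is $(2s)_k\xi^k/(k!T^k)$. Hence $\mathsf O_iP=\mathsf O\phi$ with $\deg\phi\le2\tau^2N\le A$ and $\log\|\phi\|\le C\tau^3N\le A$. For $\mathsf C$, exchange the roles of $x$ and $\xi$.
\end{proof}

Let $s_1\ge s_2\ge\cdots$ be the singular values of $S$.

\begin{lemm}\label{l:sing}
We have $s_{r_0+1}\le e^{5A}$, and
\begin{gather}
\|Sf\|\le e^{5A}\big(\|f\|+\|\Pi_iSf\|\big),\qquad i=3,4,\label{e:visible}\\
|\det(1-\mathsf M)|\prod_{j\le r_0}\max(1,s_j)\ge e^{Q_*-6r_0A}.\label{e:product}
\end{gather}
\end{lemm}
\begin{proof}
By Lemma~\ref{l:obs} there is $K_i=K_i\Pi_i$, of rank at most $r_0$ and norm at most $e^{3A}$, such that $\mathsf CK_i\mathsf O^{\mathsf T}$ is within $e^{-8G}$ of $W^{1/2}KW^{1/2}$ in trace norm. By Lemma~\ref{l:rank}, the operator $\mathsf N_i=1-\mathsf M-\mathsf CK_i\mathsf O^{\mathsf T}$ has $|\det\mathsf N_i|\ge e^{Q_*}/2$, and $S_i=\mathsf O^{\mathsf T}\mathsf N_i^{-1}\mathsf C$ has norm at most $e^{9G}$. All three claims now follow from $G=o(A)$ and the identities
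\[
\begin{gathered}
S-S^0=S_i-S_iK_i(S-S^0),\\
\det\mathsf N_i=\det(1-\mathsf M)\det\big(1-K_i(S-S^0)\big).
\end{gathered}\qedhere
\]
\end{proof}

\subsection{Wronskians}

\begin{lemm}\label{l:wronski}
Let $u_1,\dots,u_r$, $r\le r_0$, be an orthonormal basis of a subspace $U\subset\mathcal H$ on which $\|\Pi_iu\|\ge e^{-6A}\|u\|$ for $i=3,4$. Then
\[
\mathcal D(y_3,y_4,t)=\det\big(\Psi(u_j,u_k)\big)_{j,k\le r}
\]
has modulus at least $e^{-Cr_0^2A\tau^2}$ somewhere in each polydisc of radius $T^{-2}$ centered at a point $(0,0,t)$ with $|t|\le1/16$.
\end{lemm}
\begin{proof}
By Cauchy's estimates and Lemma~\ref{l:three}, each component of $u\in U$ has supremum at least $e^{-CA\tau}\|u\|$ on every disc of radius $1/T$ in $\{|y|\le1/10\}$.

Take an orthonormal family in $U$, and consider its components in one summand. Let $m_k$ be the largest modulus on $|y|\le1/10$ of a Wronskian of $k$ of these functions, with $m_0=1$. We claim that, for $k$ up to the size of the family,
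\begin{equation}\label{e:mk}
\log m_k\ge-Ck^2A\tau.
\end{equation}
This is clear for $k=1$. Suppose it holds up to $k$, and let $\mathcal W=\mathcal W(f_1,\dots,f_k)$ attain $m_k$. By the three circle theorem, $|\mathcal W|\le2m_k$ for $|y|\le1/10+T^{-3\alpha}$. Hence $|\mathcal W|\ge m_k/2$ on some disc $D\subset\{|y|\le1/10\}$ of radius $1/T$.

Let $f$ be another function of the family. On $D$ solve $f^{(l)}=\sum_jc_jf_j^{(l)}$, $l<k$, for functions $c_j$. Variation of constants gives
\[
c_j'=\pm\,\mathcal W(f_1,\dots,f_k,f)\,\mathcal W(f_1,\dots,\widehat{f_j},\dots,f_k)/\mathcal W^2.
\]
Thus, for $y_0\in D$, the function $f-\sum c_j(y_0)f_j$ is $\mathcal O(k\,m_{k+1}m_{k-1}/m_k^2)$ on $D$. It is a component of an element of $U$ of norm at least $1$. So $m_{k+1}m_{k-1}/m_k^2\ge e^{-CA\tau}$, and \eqref{e:mk} follows by summing twice.

For $k+k'=r$, let $\mathcal W_{k,k'}(y_3,y_4)$ be the determinant on $U$ of the first $k$ Taylor coefficients at $y_3$ in the first summand and the first $k'$ at $y_4$ in the second. Choose $y_3$ by \eqref{e:mk}. Then apply \eqref{e:mk} in the second summand to the common kernel of these $k$ functionals. This gives $\sup|\mathcal W_{k,k'}|\ge e^{-Cr^2A\tau}$. These functions are at most $e^{Cr^2\tau}$ on $|y_3|,|y_4|\le1/4$. By Lemma~\ref{l:psh}, a lower bound of the same form holds for $|\mathcal W_{k,k'}\mathcal W_{k',k}|$ at some point with $|y_3|,|y_4|\le1/8$.

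Take $k=\lfloor r/2\rfloor$. By the Cauchy--Binet formula, the lowest coefficient of $\mathcal D$ in $t$ is
\[
\pm\,n\,\mathcal W_{k,k'}\mathcal W_{k',k}\prod_{j<k}\frac{j!}{(2s)_j}\prod_{j<k'}\frac{j!}{(2s)_j}.
\]
Here $n=1$ for even $r$. For odd $r$ we have $n=2$, the two terms being equal because $\Psi$ is symmetric. The two products are at least $(3T)^{-r^2}$ in modulus. By Cauchy's estimate, $|\mathcal D|\ge e^{-Cr^2A\tau}$ at some point with $|t|=1/16$. Lemma~\ref{l:three} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{l:main}(2)}
Let $\Delta=T^{1.5\alpha}$. At most $r_0$ singular values exceed $e^{5A}$, and $r_0\Delta=o(\Lambda)$. So there is $\Lambda'\in[2\Lambda,3\Lambda]$ such that no $\log s_j$ lies within $\Delta$ of $\Lambda'$. Let $r\le r_0$ be the number of singular values above $e^{\Lambda'}$.

Since $S$ is compact and symmetric, Takagi's factorization gives
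\[
S=\sum_{j\le r}s_ju_ju_j^{\mathsf T}+S',\qquad\|S'\|\le e^{\Lambda'-\Delta},
\]
with orthonormal $u_j$ and $S\bar u_j=s_ju_j$. By \eqref{e:visible}, their span satisfies the hypothesis of Lemma~\ref{l:wronski}.

The imaginary value of $\zeta_2$ with $|\kappa|=e^{-\Lambda'}$ is $-i(\Lambda'+\mathcal O(G))/T$. By Lemma~\ref{l:wronski}, we can move it by at most $1/T$, and choose $|\zeta_3|,|\zeta_4|\le T^{-3}$, so that
\[
|\kappa|\asymp e^{-\Lambda'},\qquad|\mathcal D|\ge e^{-Cr_0^2A\tau^2}\ge e^{-\Delta/4}.
\]
If $r=0$, we read $\mathcal D=1$. Let $\mathsf U$ be the matrix with columns $u_j$, and let $\Sigma=\operatorname{diag}(s_1,\dots,s_r)$. Then
\[
\det(1-\kappa S\Psi)=\det(1-\kappa S'\Psi)\,\det(-\kappa\Sigma)\,\det\big(\mathsf U^{\mathsf T}\Psi(1-\kappa S'\Psi)^{-1}\mathsf U-(\kappa\Sigma)^{-1}\big).
\]
The first factor is $1+o(1)$. The last is $\mathcal D+\mathcal O(C^re^{-\Delta})$, so its modulus is at least $e^{-\Delta/3}$. Also
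\[
|\det(\kappa\Sigma)|\ge e^{-4r_0\Lambda}\prod_{j\le r_0}\max(1,s_j).
\]
By \eqref{e:factor} and \eqref{e:product},
\[
\log|Z'(s,\zeta)|\ge Q_*-Cr_0\Lambda\ge Q_*-CT^{1.8\alpha}\ge Q_*/2.\qed
\]

\subsection{Proof of Lemma~\ref{l:main}(1)}
We return to the matrix of \S\ref{s:transfer}, with all letters and with the parameters just chosen. Shifting $p_3,p_4$ changes $x_a,\xi_a,\log\lambda_a$ by $\mathcal O(T^{-3})$, so \eqref{e:omega} still holds. For $s'\in\mathcal R$ we have
\[
|(q_a\lambda_a)^{s'}|\le e^{3G}|\lambda_a|^{\sigma/2},
\]
because $|q|^{-\mu}\le e^G$ and $\Imag\zeta_2<0$. So the row $(a,j)$ has $\ell^2$ norm at most $e^{4G}|\lambda_a|^{\sigma/4}T^{-j/4}$. By \eqref{e:det} and Hadamard's inequality,
\[
\log|Z'(s',\zeta)|\le1+\sum_{a,j}\log\big(1+e^{4G}|\lambda_a|^{\sigma/4}T^{-j/4}\big).
\]
The terms with $|\lambda_a|<e^{-20L}$ or $j>20\mu$ contribute $o(1)$. There are $\mathcal O(T^{\alpha/20}\mu)$ other terms, each of size $\mathcal O(G)$. The total is at most $T^{3\alpha}$.\qed

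\appendix
\section{Confluent Vandermonde determinants}\label{s:vander}

\begin{lemm}\label{l:vander}
Let $x_1,\dots,x_n$ be bounded complex numbers with pairwise distances at least $\varrho\in(0,1]$. Let $I,I_1,\dots,I_n\subset\mathbb N_0$ have cardinalities $d,d_1,\dots,d_n$, with $d=\sum d_e\le J$. Then
\[
\Big|\det\Big(\binom jkx_e^{j-k}\Big)_{j\in I;\ e,\,k\in I_e}\Big|\le(CJ)^{\exc I}\Big(\frac{CJ^2}\varrho\Big)^{\sum\exc I_e}\prod_{e<e'}|x_e-x_{e'}|^{d_ed_{e'}},
\]
with equality when all the excesses vanish.
\end{lemm}
\begin{proof}
The case of equality is the classical confluent Vandermonde formula. In general, take $d$ variables, $d_e$ of them of the form $z=x_e+v$. Then
\[
\det(z_i^j)_{j\in I}=\pm\,\mathsf s(z)\prod_{i<i'}(z_i-z_{i'}),
\]
where $\mathsf s$ is a Schur polynomial of degree $\exc I$. Its coefficients are nonnegative and sum to at most $d^{\exc I}$.

The determinant we want is the coefficient of $\prod_e\det(v_i^k)_{k\in I_e}$ in this polynomial. Such products of alternants are orthogonal on the torus $|v_i|=\varrho/J^2$. The norm of this one is $(\varrho/J^2)^{\sum\exc I_e}$ times the norm of the product of the Vandermonde determinants of the $n$ groups.

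On the torus, $|\mathsf s|\le(CJ)^{\exc I}$. The factors $z_i-z_{i'}$ from different groups have product at most $3\prod|x_e-x_{e'}|^{d_ed_{e'}}$. Bessel's inequality gives the claim, the factor $3$ being absorbed into $C$ when some excess is positive.
\end{proof}

\end{document}
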